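\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bR}{\mathbb R}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A shear criterion for the Einstein--Euler equations]{A shear criterion for the breakdown of the Einstein--Euler equations}
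\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth solution of the Einstein--Euler equations continues across a uniformly spacelike boundary if its thermodynamic state stays in a compact set and the running maximum of the shear of the fluid is integrable in time. Nothing is assumed about the expansion, vorticity, acceleration or curvature, and no gauge condition is imposed. The criterion is local, and holds for general equations of state in every dimension $n+1\ge4$. In particular, it answers a question of Shao in the case of perfect fluids.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

A basic problem for a nonlinear evolution equation is to find the quantities which must blow up at a singularity. For incompressible ideal fluids, Beale, Kato and Majda \cite{BKM} showed that the vorticity is such a quantity, and Ponce \cite{Po} proved the same for the rate of strain. For the vacuum Einstein equations in dimension $3+1$, Anderson \cite{A2} proved that a constant mean curvature foliation continues while the spacetime curvature is bounded. Klainerman and Rodnianski \cite{KR} replaced the curvature by the second fundamental form and the logarithmic gradient of the lapse. Their sup norm was weakened to $L^2_tL^\infty_x$ by Parlongue \cite{Pa}, for maximal foliations, and to $L^1_tL^\infty_x$ by Wang \cite{W}. Shao \cite{Sh} extended the criterion to scalar and Maxwell fields.

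These geometric first order criteria do not cover fluids, and Shao \cite[Section 1.4]{Sh} left open whether there is one for the Einstein--Euler equations. The proofs in \cite{KR,Sh,W} represent the curvature by integrals over light cones, whereas a fluid has its own characteristics, which can focus into shocks \cite{Ch}. The classical energy method gives a criterion involving all first derivatives of the metric and of the fluid variables in wave coordinates. Continuation results in plane symmetry were obtained by Rendall and St\aa hl \cite{RS}.

In this paper we show that a single kinematic quantity suffices, namely the shear of the fluid. It detects both the singularities of the fluid and those of the gravitational field. The underlying reason is that every sound wave, vorticity wave and gravitational wave shears the fluid through which it passes. Once the shear is regarded as given, and the entropy has been controlled by transport, the equations become an overdetermined elliptic system on spacetime.

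\subsection{Statement of the main results}

Let $n\ge3$. An equation of state is a smooth function $\rho(\nu,S)$ of the particle density $\nu$ and the specific entropy $S$, defined on an open rectangle $\cO\subset(0,\infty)\times\bR$. The pressure is $p=\nu\rho_\nu-\rho$. We assume that the enthalpy $f$ and the sound speed $c_s$ satisfy
\[
f:=\rho_\nu>0,\qquad 0<c_s^2:=\nu\rho_{\nu\nu}/\rho_\nu\le1 .
\]
We study smooth solutions, on a manifold $\cM^{n+1}$, of
\begin{equation}\label{EE}
\left\{
\begin{array}{l}
\ric-\frac12Rg+\Lambda g=\kappa\mathbf T,\qquad \mathbf T=(\rho+p)\,u\otimes u+p\,g,\\[4pt]
\dv\mathbf T=0,\qquad \dv(\nu u)=0,\qquad u(S)=0 .
\end{array}\right.
\end{equation}
Here $u$ is a future unit timelike vector field, $(\nu,S)$ takes values in $\cO$, and $\kappa,\Lambda$ are real constants. With $h=g+u\otimes u$ and $\theta=\dv u$, the shear is
\[
\sigma=\tfrac12\mathcal L_uh-\tfrac1n\theta h .
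\]
The integral curves of $u$ are called fluid lines.

\begin{definition}
A \emph{uniformly spacelike tube} is a smoothly embedded copy of $B\times[0,T)$ in $\cM$, where $B\subset\bR^n$ is an open ball and $T<\infty$, such that the curves $\{x\}\times[0,T)$ are fluid lines and the coordinate $t\in[0,T)$ satisfies
\begin{equation}\label{tube}
u(t)\le C_0,\qquad u(t)-|dt|_h\ge C_0^{-1}
\end{equation}
for some constant $C_0$.
\end{definition}

Condition \eqref{tube} means that the level sets of $t$ are spacelike, that their lapse is bounded above and below, and that the Lorentz factor of $u$ relative to them is bounded. It places no restriction on their second fundamental form or on derivatives of the lapse. Our first result is local.

\begin{theorem}\label{main1}
Let $\cM$ be a maximal globally hyperbolic development of smooth initial data for \eqref{EE}, and let $B\times[0,T)$ be a uniformly spacelike tube in $\cM$. Suppose that on the tube $(\nu,S)$ stays in a compact subset of $\cO$, and that
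\begin{equation}\label{shear}
\int_0^T\Big(\sup_{B\times[0,t]}|\sigma|\Big)\,dt<\infty .
\end{equation}
Then every fluid line $\{x\}\times[0,T)$ has a future endpoint in $\cM$.
\end{theorem}

There are two difficulties. First, the shear says nothing directly about compression, so the density is only known to be bounded, and the metric is not known to be continuous up to $t=T$ in any coordinates. We deal with this by a blow-up argument in the manner of Anderson \cite{A1} and Anderson--Cheeger \cite{AC}, together with a Liouville theorem for shear-free flows. Second, elliptic estimates lose a logarithm in $L^\infty$, as in \cite{BKM}. We therefore need an energy estimate whose growth rate is linear in the connection. It is obtained from the tensor interpolation inequalities of Hamilton \cite[Section 12]{Ham}, by writing the curvature as a derivative of the connection and integrating by parts against a weight. A similar weighted integration by parts, with the Ricci potential in place of the connection, is used for the K\"ahler--Ricci flow in \cite[Section 3.4]{HJST}.

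For spatially closed spacetimes we obtain the following breakdown criterion.

\begin{theorem}\label{main2}
Let $\cM$ be as in Theorem \ref{main1}. Let $\cM_*=\bigcup_{0\le t<T}\Sigma_t\subset\cM$, with $T<\infty$, be smoothly foliated by compact Cauchy hypersurfaces so that \eqref{tube} holds. Suppose that on $\cM_*$ the state $(\nu,S)$ stays in a compact subset of $\cO$, and that
\[
\int_0^T\sup_{t'\le t}\|\sigma\|_{L^\infty(\Sigma_{t'})}\,dt<\infty .
\]
Then $\cM_*$ has compact closure in $\cM$. In particular, the solution extends smoothly beyond $\cM_*$, and the curvature, the fluid variables and all their covariant derivatives are bounded on $\cM_*$ with respect to $g+2u\otimes u$.
\end{theorem}

\begin{remark}
The case $\kappa=0$ is allowed, so the theorems apply to the relativistic Euler equations on Minkowski space or on any vacuum background. Condition \eqref{shear} is scale invariant. It holds if $|\sigma|\le C(T-t)^{-1}|\log(T-t)|^{-1-\delta}$ near $T$ for some $\delta>0$. This rate is optimal up to the logarithm, since plane simple waves in Minkowski space break with $|\sigma|\sim(T-t)^{-1}$. The hypothesis on the state cannot be dropped, since collapsing Friedmann solutions have $\sigma=0$. We do not know whether the running maximum in \eqref{shear} can be replaced by the maximum over a single slice.
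\end{remark}

The plan of the paper is the following.

Section \ref{sec2} fixes the notation and collects the linear estimates and the facts about the Cauchy problem that we use.

In Section \ref{sec3}, we derive the elliptic system and show that the rescalings of the solution at the end of a fluid line approach a constant state on Minkowski space (Proposition \ref{flat}).

In Section \ref{sec4}, we bound the higher derivatives of these rescalings and prove Theorems \ref{main1} and \ref{main2}.

\section{Conventions and preliminary results}\label{sec2}

\subsection{Notation and the comoving metric}
We put $d=n+1$ and $q=4d$, so that $W^{1,q}\subset C^{3/4}$ in dimension $d$. Define
\[
\xi=f^{-1}u,\qquad \eta=-f\,g(u,\cdot),\qquad \bar h=\nu^{2/n}h,\qquad G=\eta\otimes\eta+\bar h .
\]
Then $G$ is a Riemannian metric, $\eta=G(\xi,\cdot)$, $G(\xi,\xi)=1$, and
\begin{equation}\label{gfromG}
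g=\nu^{-2/n}(G-\eta\otimes\eta)-f^{-2}\eta\otimes\eta .
\end{equation}
Norms and inner products of tensors are taken with respect to $G$, which is uniformly equivalent to $g+2u\otimes u$ when the state stays in a compact set. The connection $\nabla$, the curvature $\Rm$ and the Christoffel symbols $\Gamma$ are those of $g$. Integrals over spacetime regions use the volume form of $g$ unless coordinates are indicated.

We have $\rho+p=\nu f$ and $dp=\nu\,df-\rho_S\,dS$. The fluid equations give
\begin{equation}\label{euler}
u(\nu)=-\nu\theta,\qquad u(p)=-c_s^2\nu f\theta,\qquad \nu f\,u^a\nabla_au_b+h_b^a\nabla_ap=0 .
\end{equation}
The first equation implies $\mathcal L_\xi\bar h=2f^{-1}\nu^{2/n}\sigma$. By Cartan's formula, the last one implies $\mathcal L_\xi\eta=-(\nu f)^{-1}\rho_S\,dS$. Hence
\begin{equation}\label{pi}
\pi:=\mathcal L_\xi G=\frac{2\nu^{2/n}}{f}\,\sigma-\frac{\rho_S}{\nu f}\,(\eta\otimes dS+dS\otimes\eta).
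\end{equation}
The expansion, the vorticity and the acceleration are all absent from \eqref{pi}.

For energy estimates we use a covariant symmetric form of the fluid equations (cf.\ \cite{Fr}). Let $V=e^pu$ and $U=(V,S)$. Since $p_\nu>0$, the quantities $u,\nu,f,G$ are smooth functions of $(g,U)$. Put
\[
A^a_{bc}=u^a\Big(\frac{u_bu_c}{c_s^2\nu f}+\nu f\,h_{bc}\Big)-u_bh^a_c-u_ch^a_b .
\]
By \eqref{euler} we have $A^a_{bc}\nabla_aV^c=0$. Together with $u(S)=0$, this is a symmetric system
\begin{equation}\label{sym}
\mathbf A^a\nabla_aU=0,\qquad \mathbf A^a=A^a\oplus u^a .
\end{equation}
If $X=X^0u+X'$ with $X'\perp u$, then for every covector $\ell$,
\begin{equation}\label{pos}
\ell_aA^a_{bc}X^bX^c\ge\big(\ell(u)-c_s|\ell|_h\big)\Big(\frac{(X^0)^2}{c_s^2\nu f}+\nu f\,|X'|_h^2\Big).
\end{equation}

The Einstein equation has the form $\ric=\cT$, where $\cT$ is a smooth function of $(g,U)$. \emph{Rescaling by $r$} means replacing $(g,u,\nu,S)$ by $(r^{-2}g,ru,\nu,S)$ and dividing the coordinates by $r$. It multiplies $\kappa$ and $\Lambda$ by $r^2$, so the rescaled solution satisfies
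\begin{equation}\label{ric}
\ric=r^2\cT .
\end{equation}

\subsection{Elliptic and interpolation estimates}
A system $P=(P^{ab})$ of rectangular matrices is \emph{elliptic} if $P(\zeta)=P^{ab}\zeta_a\zeta_b$ is injective for all real $\zeta\ne0$.

\begin{lemma}\label{ell}
Let $P$ be a map from $B_R\subset\bR^d$ into a compact set $\mathcal P$ of elliptic systems, with $\|\partial P\|_{L^q}\le C_1$. There is $C=C(\mathcal P,R,C_1)$ for which the following hold.
\begin{enumerate}
\item For all $w\in W^{1,q}(B_R)$,
\[
\|\partial w\|_{L^q(B_{R/2})}\le C\big(\|\partial_a(P^{ab}\partial_bw)\|_{W^{-1,q}(B_R)}+\|w\|_{L^q(B_R)}\big).
\]
\item If $w$ and $F$ are smooth, $\partial_a(P^{ab}\partial_bw)=\partial_aF^a+\Phi$ on $B_R$, and $0<\delta\le\frac12\min\{R,1\}$, then
\[
|\partial w(0)|\le C\Big(\|\partial w\|_{L^q}+\|\Phi\|_{L^{q/2}}+\|F\|_{L^\infty}\log\frac1\delta+\delta^{3/4}\|\partial F\|_{L^q(B_\delta)}\Big).
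\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $P_0\in\mathcal P$, the symbol $P_0(\zeta)$ has the left inverse $(P_0(\zeta)^*P_0(\zeta))^{-1}P_0(\zeta)^*$, which is smooth and homogeneous of degree $-2$. Mikhlin's theorem gives
\[
\|v\|_{W^{1,q}}\le C\big(\|P_0^{ab}\partial_a\partial_bv\|_{W^{-1,q}}+\|v\|_{L^q}\big)
\]
on $\bR^d$. Part (1) follows by cutting off and freezing the coefficients on small balls, using $L^{q/2}\subset W^{-1,q}$ for the terms containing $\partial P$.

For (2), let $P_0=P(0)$. The left inverse gives a kernel $\mathcal K$, smooth away from $0$ and homogeneous of degree $1-d$, such that $\partial v(0)=\int\mathcal K\,P_0^{ab}\partial_a\partial_bv$ for compactly supported $v$. Take $v=\chi(w-w(0))$, where $\chi\in C_c^\infty(B_R)$ equals $1$ on $B_{R/2}$. Then
\[
P_0^{ab}\partial_a\partial_bv=\partial_a(\chi F^a)+\partial_a\big((P_0-P)^{ab}\partial_bv\big)+\Phi',
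\]
where $\|\Phi'\|_{L^{q/2}}\le C(\|\Phi\|_{L^{q/2}}+\|F\|_{L^\infty}+\|\partial w\|_{L^q})$. Since $q/2>d$, the last term contributes at most $C\|\Phi'\|_{L^{q/2}}$. After an integration by parts, the middle term contributes at most $C\int|y|^{3/4-d}|\partial v|\le C\|\partial w\|_{L^q}$. For the first term, H\"older's inequality on $B_\delta$ gives $C\delta^{3/4}\|\partial F\|_{L^q(B_\delta)}$, and integration by parts outside $B_\delta$ gives $C\|F\|_{L^\infty}\log(1/\delta)$.
\end{proof}

\begin{lemma}\label{GN}
Let $\mu\ge0$ be a compactly supported Lipschitz function on $\cM$, and let $\Xi\ge1$ be measurable with $|d\mu|\le C_1\Xi\mu$. Let $X_0,\dots,X_k$ be smooth tensors with $X_{j+1}=\nabla X_j$ for $j\ge1$. Suppose that on $\{\mu>0\}$
\[
|X_0|\le C_1,\qquad |\nabla G|+|X_1-\mathsf L\nabla X_0|\le C_1\Xi,
\]
where $\mathsf L$ is a fixed linear combination of permutations of indices. Then
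\[
\int\mu|X_j|^{2k/j}\le C\int\mu\big(|X_k|^2+\Xi^{2k}\big),\qquad 1\le j\le k,
\]
where $C$ depends only on $C_1,k,d,\mathsf L$ and the type of $X_0$.
\end{lemma}

\begin{proof}
Put $I=\int\mu\,\Xi^{2k}$ and $I_j=I+\int\mu|X_j|^{2k/j}$. Let $1\le j<k$. In $|X_j|^{2k/j-2}\langle X_j,X_j\rangle$, replace the last factor by $\nabla X_{j-1}$, or by $\mathsf L\nabla X_0+O(\Xi)$ if $j=1$. Integration by parts and H\"older's inequality give
\[
I_j\le I+C\,I_{j-1}^{\frac{j-1}{2k}}\Big(I_j^{1-\frac jk}I_{j+1}^{\frac{j+1}{2k}}+I_j^{1-\frac j{2k}}I^{\frac1{2k}}\Big),
\]
where the factor containing $I_{j-1}$ is absent if $j=1$. Since $I\le I_{j+1}$, Young's inequality and induction on $j$ give $I_j\le CI_{j+1}$.
\end{proof}

\subsection{Cauchy developments}\label{cauchy}
We use two standard facts about the initial value problem for \eqref{EE}.

\smallskip
\noindent\textbf{(F1) Maximality.} Let $\Sigma$ be a compact, acausal, spacelike hypersurface with boundary in a maximal globally hyperbolic development $\cM$. Then every globally hyperbolic development of the data induced on the interior of $\Sigma$ embeds in $\cM$, by a map which fixes that interior and preserves $(g,u,\nu,S)$. This follows from the theorem of Choquet-Bruhat and Geroch \cite{CG} (see also \cite[Chapter 23]{Ri}), because $\Sigma$ is contained in a spacelike Cauchy hypersurface \cite{BS}.

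\smallskip
\noindent\textbf{(F2) Cauchy stability.} There is an integer $k_0=k_0(n)$ with the following property. Consider a constant fluid state on Minkowski space, a compact spacelike disc $\Sigma$, and an integral curve of $\xi$, defined on $[0,a]$, which starts at $z\in\Sigma$ and lies in the interior of the domain of dependence of $\Sigma$. Suppose that a sequence of smooth initial data sets for \eqref{EE}, with constants $(\kappa_j,\Lambda_j)\to0$, converges in $C^{k_0}(\Sigma)$ to the induced data, and let $z_j\to z$. Then for large $j$ the integral curve of $\xi$ from $z_j$ in the $j$-th maximal development is defined on $[0,a]$. This is the continuous dependence theorem for the symmetric hyperbolic system to which \eqref{EE} reduces in wave coordinates; see \cite[Chapter IX]{CB}, \cite[Chapter 7]{HE} and \cite{Ka}.

\section{Flatness of the blow-up limits}\label{sec3}

\subsection{Set-up}\label{setup}
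Assume the hypotheses of Theorem \ref{main1}. Fix $x_0\in B$, and replace $B$ by a relatively compact ball centered at $x_0$. From now on, constants may depend on the solution and on the tube, but never on the scale. The function
\[
m(t)=1+\sup_{B\times[0,t]}|\sigma|
\]
is nondecreasing and integrable. Hence $r\,m(T-r)\le\int_{T-r}^Tm\to0$ as $r\to0$.

Define $s$ by $\xi(s)=1$ and $s|_{t=0}=0$. In the coordinates $z=(s,x)$ we have $\xi=\partial_s$ and $\bar h=\bar h_{ij}dx^idx^j$, and \eqref{tube} gives $C^{-1}\le\partial_st\le C$. Since $|\partial_s\bar h|_{\bar h}\le Cm(t)$, the matrix $(\bar h_{ij})$ is uniformly equivalent to the identity. The entropy is a fixed smooth function of $x$, so $|dS|\le C$. Now \eqref{pi} gives
\begin{equation}\label{pibound}
|\pi|+|dS|\le Cm(t).
\end{equation}
As $\pi=\partial_sG$, the matrix of $G$ in the coordinates $z$ is uniformly equivalent to the identity. Viewed as a function of $(x,t)$, it converges uniformly as $t\to T$.

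By \eqref{tube} we also have $|dt|\le C$, so $(t,x)\mapsto(s,x)$ is bi-Lipschitz. Therefore the tube is $\{0\le s<\beta(x)\}$ for a Lipschitz function $\beta$, and $G$ extends continuously to the graph of $\beta$.

We make an affine change of coordinates
\[
(s,x)\mapsto\big(s-\beta(x_0)+l_1(x-x_0),\ l_2(x-x_0)\big),
\]
with $l_1,l_2$ linear, so that the end of the chosen fluid line is $z=0$ and $G(0)=ds^2+dx^2$. We still have $\xi=\partial_s$. Let $\Omega$ be the interior of the tube in these coordinates. Near the origin, $\Omega=\{s<\beta(x)\}$ for a new Lipschitz function $\beta$ with $\beta(0)=0$, and the three quantities $T-t$, $\beta(x)-s$ and $\dist(z,\partial\Omega)$ are comparable.

\subsection{An overdetermined elliptic system}
By \emph{harmonic coordinates} we mean coordinates $y$ which are harmonic for the Riemannian metric $G$ and in which $\frac12\le(G_{ab})\le2$. In such coordinates we put
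\[
w=(G_{ab},\,\xi^a,\,\psi),\qquad\psi=\log\nu .
\]

\begin{proposition}\label{system}
In harmonic coordinates, the solution rescaled by $r\le1$ satisfies a system
\begin{equation}\label{sys}
\partial_a(P^{ab}\partial_bw)=\partial_aF^a+\Phi .
\end{equation}
Here $P$ is a smooth function of $(w,S)$ which takes values in a fixed compact set of elliptic systems, $F$ is linear in $(\pi,dS)$ with coefficients smooth in $(w,S)$, and $|\Phi|\le C(|\partial w|^2+|dS|^2+r^2)$.
\end{proposition}

\begin{proof}
By \eqref{gfromG}, $g_{ab}$ is a smooth function of $(w,S)$. We have
\begin{align}
&G_{ab}\xi^a\xi^b=1,\label{e1}\\
&G^{ab}\big(\partial_aG_{bc}-\tfrac12\partial_cG_{ab}\big)=0,\label{e2}\\
&\xi^c\partial_cG_{ab}+G_{cb}\partial_a\xi^c+G_{ac}\partial_b\xi^c=\pi_{ab},\label{e3}\\
&\partial_c\Gamma^c_{ab}-\partial_a\Gamma^c_{cb}=r^2\cT_{ab}+\Gamma*\Gamma .\label{e4}
\end{align}
The system \eqref{sys} consists of all second derivatives of \eqref{e1}, all first derivatives of \eqref{e2} and \eqref{e3}, and equation \eqref{e4}, with the terms containing $dS$ moved to the right. Since $(w,S)$ ranges over a compact set, only the ellipticity needs proof.

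Write $\zeta\odot X=\zeta\otimes X+X\otimes\zeta$. Let $(\dot G,\dot\xi,\dot\psi)$ be in the kernel of the symbol at $\zeta\ne0$, and let $\dot g$ be the corresponding variation of \eqref{gfromG} at fixed $S$. The symbols of \eqref{e3} and \eqref{e4} give
\begin{gather}
\zeta(\xi)\,\dot G+\zeta\odot G(\dot\xi,\cdot)=0,\label{s3}\\
g^{-1}(\zeta,\zeta)\,\dot g=\zeta\odot Y,\qquad Y_a=g^{bc}\dot g_{ab}\zeta_c-\tfrac12(\tr_g\dot g)\zeta_a .\label{s4}
\end{gather}
If $\dot G=\zeta\odot X$ for some $X$, then the symbol of \eqref{e2} reads $|\zeta|^2X=0$. Thus
\begin{equation}\label{s2}
\dot G=\zeta\odot X\quad\Longrightarrow\quad X=0 .
\end{equation}
Let $u,e_1,\dots,e_n$ be a $g$-orthonormal frame.

\emph{Case 1: $\zeta(\xi)\ne0$.} By \eqref{s3} and \eqref{s2}, we have $\dot G=0$ and $\dot\xi=0$. Hence
\[
\dot g=\dot\psi\,\big(2c_s^2\,u\otimes u-\tfrac2nh\big),\qquad Y(e_i)=\dot\psi\,\big(1+c_s^2-\tfrac2n\big)\zeta(e_i).
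\]
Suppose that $\dot\psi\ne0$. Then $\dot g$ has rank $d$, while $\zeta\odot Y$ has rank at most two. So \eqref{s4} forces $\zeta$ to be null and $Y=0$. But a null covector has $\zeta(e_i)\neq0$ for some $i$, and then $Y(e_i)\ne0$. Therefore $\dot\psi=0$.

\emph{Case 2: $\zeta(\xi)=0$.} Now \eqref{s3} gives $\dot\xi=0$, and \eqref{e1} gives $\dot G(\xi,\xi)=0$. Since $\zeta$ is spacelike, \eqref{s4} shows that $\dot g=\zeta\odot Y'$ for some $Y'$. In particular $0=\dot g(\xi,\xi)=2c_s^2f^{-2}\dot\psi$, so $\dot\psi=0$. It follows from \eqref{gfromG} that
\[
\dot G(e_i,e_j)=\nu^{2/n}\dot g(e_i,e_j),\qquad \dot G(\xi,e_i)=-f^2\dot g(\xi,e_i).
\]
So $\dot G$ also has the form $\zeta\odot X$, and it vanishes by \eqref{s2}.
\end{proof}

\subsection{A Liouville theorem}
The next lemma will replace the missing bound on the expansion.

\begin{lemma}\label{liouville}
Let $\Omega_\infty=\{s<\beta_\infty(x)\}\subset\bR^d$, where $\beta_\infty$ is Lipschitz or identically $+\infty$. Let $S_0$ be a constant, and let $\nu\in W^{1,q}_{loc}(\Omega_\infty)$ be such that $(\nu,S_0)$ stays in a compact subset of $\cO$. If
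\begin{equation}\label{limitmetric}
g=-f(\nu,S_0)^{-2}ds^2+\nu^{-2/n}dx^2
\end{equation}
is Ricci-flat in the sense of distributions, then $\nu$ is constant.
\end{lemma}

\begin{proof}
Choose $\Psi(\nu)$ with $\Psi'=f/\nu>0$, and put $\varphi=\nu^{-(n-2)/(2n)}$. If $\nu$ is smooth, the level sets of $s$ are umbilic, with unit normal $u=f\partial_s$ and mean curvature $\theta=-\partial_s\Psi(\nu)$. The Codazzi and Gauss equations read
\begin{align*}
\ric(u,\partial_i)&=-\tfrac{n-1}n\,\partial_i\theta,\\
2\ric(u,u)+R&=-\tfrac{4(n-1)}{n-2}\,\varphi^{-\frac{n+2}{n-2}}\Delta_x\varphi+\tfrac{n-1}n\,\theta^2 .
\end{align*}
As maps of $\nu$, both sides are continuous from $W^{1,q}_{loc}$ to $W^{-1,2}_{loc}$. By mollification, our function $\nu$ therefore satisfies
\begin{equation}\label{constraints}
\partial_i\theta=0,\qquad \Delta_x\varphi=\tfrac{n-2}{4n}\,\theta^2\varphi^{\frac{n+2}{n-2}} .
\end{equation}

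The connected set $\Omega_\infty$ is a union of open cones $\{s<s_1-C|x-x_1|\}$, so it suffices to work in one such cone. There $\theta=\theta(s)$, and $\Psi(\nu)=a(s)+b(x)$ for continuous functions $a$ and $b$, with $a$ bounded. For almost every $s$, the second equation in \eqref{constraints} holds weakly on a ball of radius $(s_1-s)/C$. Since $\varphi$ is bounded above and below, testing against a cutoff function gives
\[
\theta(s)^2\le C(s_1-s)^{-2}.
\]
Choose a sequence of such times tending to $-\infty$ along which $a$ converges. Along it, $\varphi(s,\cdot)$ converges locally uniformly to a bounded harmonic function on $\bR^n$, which must be constant. This limit is a strictly monotone function of $b$, so $b$ is constant. Thus $\varphi$ depends only on $s$, and \eqref{constraints} gives $\theta=0$. Hence $\nu$ is constant.
\end{proof}

\subsection{Lower bound for the regularity scale}

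\begin{definition}
A radius $R$ is \emph{admissible} at $z\in\Omega$ if the Euclidean ball $B(z,R)$ lies in $\Omega$ and carries harmonic coordinates with $R^{q-d}\int|\partial w|^q\,dy\le1$. The \emph{regularity scale} $\fr(z)$ is the supremum of the admissible radii.
\end{definition}

Any radius smaller than an admissible one is admissible, and $\fr$ scales like a length. Since the solution is smooth, $\fr$ has a positive lower bound on each compact subset of $\Omega$.

Let $z_i\in\overline\Omega$ tend to $0$ and let $r_i\to0$. We translate $z_i$ to the origin and rescale by $r_i$. Along a subsequence, the rescaled graphs of $\beta$ converge locally uniformly, possibly to $+\infty$. This defines a limit domain $\Omega_\infty$ as in Lemma \ref{liouville}.

\begin{lemma}\label{compact}
Suppose that the rescaled regularity scales are bounded below on each compact subset of $\Omega_\infty$, uniformly for large $i$. Then along a subsequence there are harmonic coordinates $y_i$, on open sets exhausting $\Omega_\infty$, such that on every compact $Z\subset\Omega_\infty$
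\begin{equation}\label{conv}
\sup_Z\big(|y_i-z|+|G_{ab}-\delta_{ab}|+|\xi^a-\delta^a_0|\big)+\osc_Z\nu+\|\partial w\|_{L^q(Z)}\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $G$ is continuous at $0$, the rescaled metrics $G_i$ converge locally uniformly to the Euclidean metric in the coordinates $z$. Similarly, $S_i$ converges to a constant $S_0$. On a compact subset of $\Omega_\infty$ we have $T-t\ge r_i/C$. So by \eqref{pibound} the rescaled tensors satisfy
\begin{equation}\label{pismall}
|\pi_i|+|dS_i|\le Cr_i\,m(T-r_i/C)\to0 .
\end{equation}

On a smooth domain $D\Subset\Omega_\infty$, solve $\Delta_{G_i}y_i=0$ with $y_i=z$ on $\partial D$. In the coordinates $z$,
\[
\partial_a\Big(\sqrt{\det G_i}\,G_i^{ab}\partial_b(y_i^c-z^c)\Big)=-\partial_a\Big(\sqrt{\det G_i}\,G_i^{ac}-\delta^{ac}\Big),
\]
so $y_i\to z$ in $W^{1,2}(D)$. Letting $D$ exhaust $\Omega_\infty$ slowly, we obtain $y_i\to z$ in $W^{1,2}_{loc}(\Omega_\infty)$.

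In the admissible charts provided by the hypothesis, we have $G^{ab}\partial_a\partial_by_i=0$, with coefficients bounded in $C^{3/4}$. By Schauder estimates, $y_i$ is locally bounded in $C^2$ in these charts. Hence the functions $y_i$, $G_i^{-1}(dy_i^a,dy_i^b)$ and $\xi(y_i^a)$ are locally equicontinuous. They converge in $L^1_{loc}$, and therefore locally uniformly, to $z$, $\delta^{ab}$ and $\delta^a_0$.

Fix a compact set. By the inverse function theorem, for large $i$ the map $y_i$ is a diffeomorphism on balls of a uniform radius about its points. Since $y_i\to z$ uniformly, $y_i$ is injective on the whole compact set. Thus the $y_i$ are harmonic coordinates whose domains and images exhaust $\Omega_\infty$. The transition maps to the admissible charts are bounded in $C^2$, so in the new coordinates $w_i$ is bounded in $W^{1,q}_{loc}$.

After passing to a subsequence, $w_i$ and $P_i$ converge locally uniformly. The terms $\Phi_i$ are bounded in $L^{q/2}_{loc}$, so we may assume that they converge in $W^{-1,q}_{loc}$. By \eqref{pismall}, $F_i\to0$ locally uniformly. Applying Lemma \ref{ell}(1) to
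\[
\partial\big(P_i\,\partial(w_i-w_j)\big)=\partial\big((P_j-P_i)\partial w_j+F_i-F_j\big)+\Phi_i-\Phi_j,
\]
we see that $w_i$ converges strongly in $W^{1,q}_{loc}$. The limit has the form $(\delta_{ab},\delta^a_0,\psi_\infty)$. Consequently $g_i$ converges in $W^{1,q}_{loc}$ to a metric of the form \eqref{limitmetric}, which is Ricci-flat by \eqref{ric}. By Lemma \ref{liouville}, $\psi_\infty$ is constant, and \eqref{conv} follows.
\end{proof}

When we rescale by $r$ about the origin, we write $\tau=(T-t)/r$. For $0<\lambda<1$ we put, in the rescaled coordinates,
\[
\cW_\lambda=\{\lambda/2<\tau<5,\ |x|<1/\lambda\}.
\]

\begin{proposition}\label{flat}
Fix $\lambda$. For small $r$, the solution rescaled by $r$ about the origin has harmonic coordinates $y$ on $\cW_\lambda$ such that, as $r\to0$,
\[
\sup_{\cW_\lambda}\big(|y-z|+|G_{ab}-\delta_{ab}|+|\xi^a-\delta^a_0|\big)+\osc_{\cW_\lambda}\nu+\|\partial w\|_{L^q(\cW_\lambda)}\longrightarrow0 .
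\]
\end{proposition}

\begin{proof}
We first show that $\fr(z)\ge C^{-1}\dist(z,\partial\Omega)$ near the origin. If not, there are points $z_i'\to0$ such that $\fr(z_i')/d_i\to0$, where $d_i=\frac12\dist(z_i',\partial\Omega)$. On $B(z_i',d_i)$, the function $\fr(z)/(d_i-|z-z_i'|)$ has a positive infimum. Choose a point $z_i$ where it is at most twice this infimum, and put
\[
r_i=\fr(z_i),\qquad d_i'=d_i-|z_i-z_i'| .
\]
Then $r_i/d_i'\to0$, and $\fr\ge r_i/4$ on $B(z_i,d_i'/2)$. So Lemma \ref{compact} applies, with $\Omega_\infty=\bR^d$. It shows that $2r_i$ is admissible at $z_i$ for some $i$, a contradiction.

Now take $z_i=0$ and any sequence $r_i\to0$. The lower bound just proved gives the hypothesis of Lemma \ref{compact}. Since $\tau$ is comparable to the distance to the boundary, the sets $\cW_\lambda$ eventually lie in a fixed compact subset of $\Omega_\infty$. Hence the conclusion holds along a subsequence of every sequence $r_i\to0$, which proves the proposition.
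\end{proof}

\section{Higher order estimates and continuation}\label{sec4}

We work with the solution rescaled by a small $r$ about the origin, in the coordinates of Proposition \ref{flat}. Fix an integer $K\ge d+2$. The covector $-d\tau$ satisfies the inequalities \eqref{tube} in the rescaled metric, and $|d|x||\le C$. So we can fix $b\in(0,1)$, as small as we like, such that
\begin{equation}\label{aperture}
\ell(u)\ge|\ell|_h\qquad\text{for }\ \ell=-d\tau+b\,d|x| .
\end{equation}
The parameter $\lambda\in(0,b/10)$ will be chosen later. \emph{Constants $C$ may depend on $K$ and $b$ but not on $\lambda$, while constants $C_\lambda$ may depend on $\lambda$ as well.} The scale $r$ is always assumed small in terms of $\lambda$.

For $0\le\alpha\le1$ we define a decreasing family of compact subsets of $\cW_\lambda$ by
\[
\cD_\alpha=\{(1+\alpha)\lambda\le\tau\le4-\alpha,\ \ b|x|\le\tau+2-\alpha\}.
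\]
We also put
\[
\fe=|\nabla^{K-1}\Rm|^2+|\nabla^KU|^2,\qquad Q=\{2\le\tau\le4,\ b|x|\le6\},\qquad \cN(r)=\int_Q\fe .
\]
Seen at scale $r$, the set $Q$ belonging to the scale $\lambda r$ lies in $\cD_1$. Therefore
\begin{equation}\label{scaling}
\cN(\lambda r)\le\lambda^{2K-d}\int_{\cD_1}\fe .
\end{equation}

\subsection{Weighted energy estimate}

\begin{lemma}\label{energy}
Let $\alpha\ge0$ and $\varpi>0$ satisfy $\alpha+2\varpi\le1$. Suppose that $|\Gamma|+|\nabla U|\le M$ on $\cD_\alpha$, where $M\ge1$. Then
\begin{align}
\sum_{j=1}^K\int_{\cD_{\alpha+\varpi}}\big(|\nabla^{j-1}\Rm|^2+|\nabla^jU|^2\big)&\le Ce^{CM}\varpi^{-2K}\big(\cN(r)+\lambda^{-2K}\big),\label{L2}\\
\sum_{j=1}^{K-d}\sup_{\cD_{\alpha+2\varpi}}\big(|\nabla^{j-1}\Rm|^2+|\nabla^jU|^2\big)&\le C_\lambda e^{CM}\varpi^{-C}\big(1+\cN(r)\big).\label{Linfty}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: the current.} Regard $W=\nabla^{K-1}\Rm$ as a tensor-valued two-form in one pair of curvature indices, and $X=\nabla^KV$ as a tensor-valued vector field. Pair the remaining indices with $G$, and put
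\[
J^a=A^a_{bc}\langle X^b,X^c\rangle+u^a|\nabla^KS|^2-\Big(\langle W^{ac},W_{bc}\rangle-\tfrac14\delta^a_b\langle W^{ce},W_{ce}\rangle\Big)u^b .
\]
The last term is a sum of Maxwell energy currents. It is future causal, and its energy density is comparable to $|W|^2$. Together with \eqref{pos} and $c_s\le1$, this gives
\begin{equation}\label{Jpos}
|J|\le C\fe,\qquad \ell(J)\ge C^{-1}\big(\ell(u)-|\ell|_h\big)\fe\quad\text{if }\ \ell(u)\ge|\ell|_h .
\end{equation}
By the symmetry of $\mathbf A$ and the divergence identity for the Maxwell tensor,
\[
|\dv J|\le CM\fe+C\fe^{1/2}|E|,\qquad E=\big(\mathbf A^a\nabla_a\nabla^KU,\ \nabla_{[a}W_{bc]},\ \nabla^aW_{ab}\big).
\]
Differentiate \eqref{sym} $K$ times. Differentiate the second Bianchi identity and its contraction $K-1$ times, and use \eqref{ric}. After commuting derivatives, we find that $E$ is a sum of terms of the following types:
\begin{equation}\label{terms}
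\begin{aligned}
&\nabla^{i+1}\mathbf A*\nabla^{j+1}U &&(i+j=K-1),\\
&\mathbf A*\nabla^{i-1}\Rm*\nabla^jU &&(i+j=K,\ i\ge1),\\
&\nabla^{i-1}\Rm*\nabla^{j-1}\Rm &&(i+j=K,\ i,j\ge1),\\
&r^2\nabla^K\cT .
\end{aligned}
\end{equation}

\emph{Step 2: interpolation.} Let $\phi$ be the positive part of
\[
\min\Big\{1,\ \frac{\tau-(1+\alpha)\lambda}{\varpi\lambda},\ \frac{\tau+2-\alpha-b|x|}{\varpi},\ \frac{4-\alpha-\tau}{\varpi}\Big\}.
\]
It is supported in $\cD_\alpha$ and equals $1$ on $\cD_{\alpha+\varpi}$. For a constant $L\ge M$ put
\[
\mu=\phi^{2K}e^{L\tau},\qquad \Xi=\frac{L}{\varpi\lambda\phi},\qquad \cE=\int\mu\big(\fe+M^2\Xi^{2K}\big),
\]
where we integrate over $\{\phi>0\}$. Then $|d\mu|\le C\Xi\mu$ and $|\nabla G|\le C\Xi$.

We apply Lemma \ref{GN} three times. First take $X_0=U$ and $k=K$. By the chain rule and H\"older's inequality, each of the tensors $Z=U,\mathbf A,\cT$ satisfies
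\begin{equation}\label{i1}
\int\mu|\nabla^jZ|^{2K/j}\le C\cE,\qquad 1\le j\le K .
\end{equation}
Next take $X_0=M^{-1}\nabla Z$ and $k=K-1$. Using \eqref{i1} with $j=K$, we get
\begin{equation}\label{i2}
\int\mu\,|M^{-1}\nabla^{j+1}Z|^{2(K-1)/j}\le CM^{-2}\cE,\qquad 1\le j\le K-1 .
\end{equation}
Finally, regard $\Gamma$ as a tensor in the fixed chart. Then $\Rm=\mathsf L\nabla\Gamma+\Gamma*\Gamma$, where $\mathsf L$ is an antisymmetrization. So we may take $X_0=M^{-1}\Gamma$, $X_1=M^{-1}\Rm$ and $k=K$, which gives
\begin{equation}\label{i3}
\int\mu\,|M^{-1}\nabla^{j-1}\Rm|^{2K/j}\le CM^{-2}\cE,\qquad 1\le j\le K .
\end{equation}
We estimate the terms in \eqref{terms} by H\"older's inequality. We use \eqref{i2} for the first type, \eqref{i1} and \eqref{i3} for the second, \eqref{i3} for the third, and \eqref{i1} for the last. The result is $\int\mu|E|^2\le CM^2\cE$. Hence
\begin{equation}\label{divJ}
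\int\mu\,|\dv J|\le CM\cE,
\end{equation}
with $C$ independent of $L$.

\emph{Step 3: the divergence theorem.} Where the minimum defining $\phi$ is attained by one of its first three entries, we have $d\phi(J)\le0$ almost everywhere, by \eqref{Jpos} and \eqref{aperture}. The rest of the support of $\phi$ lies in $Q$, and there $|d\phi|\le C/\varpi$. Thus
\[
\int\mu\dv J=-\int d\mu(J)\ge C^{-1}L\int\mu\,\fe-C\varpi^{-1}e^{4L}\cN(r).
\]
Choose $L=CM$ with $C$ large. Then \eqref{divJ} gives
\[
\cE\le C\varpi^{-1}e^{4L}\cN(r)+CM^2\int\mu\,\Xi^{2K}\le Ce^{CM}\varpi^{-2K}\big(\cN(r)+\lambda^{-2K}\big).
\]
Since $\mu\ge1$ on $\cD_{\alpha+\varpi}$, estimate \eqref{L2} follows from \eqref{i1} and \eqref{i3}.

For any tensor $Y$ we have $\big|d|Y|\big|\le|\nabla Y|+CM|Y|$ on $\cD_\alpha$. A ball of radius $\varpi\lambda/C$ about a point of $\cD_{\alpha+2\varpi}$ lies in $\cD_{\alpha+\varpi}$. On such a ball, apply the scalar Sobolev inequality $d$ times, lowering the reciprocal of the exponent by $1/(2d)$ each time. This gives
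\[
\sup|Y|\le C_\lambda(M/\varpi)^C\sum_{j\le d}\|\nabla^jY\|_{L^2},
\]
and \eqref{Linfty} follows from \eqref{L2}.
\end{proof}

\subsection{Logarithmic gradient estimate}
Put
\[
\ep(r)=r\,m(T-\lambda r/2),\qquad H(\alpha)=2+\sup_{\cD_\alpha}\big(|\nabla U|^2+|\nabla^2U|^2\big).
\]
By \eqref{pibound}, the rescaled solution satisfies $|\pi|+|dS|\le C\ep(r)$ on $\cW_\lambda$. Moreover $\ep(r)\to0$ as $r\to0$.

\begin{lemma}\label{log}
Let $\alpha\ge0$ and $\varpi>0$ satisfy $\alpha+\varpi\le1$. Then on $\cD_{\alpha+\varpi}$,
\[
|\Gamma|+|\nabla U|\le C+C_\lambda\,\ep(r)\log\frac{H(\alpha)}{\varpi}.
\]
\end{lemma}

\begin{proof}
About each point of $\cD_{\alpha+\varpi}$, the $y$-ball of radius $\lambda/C$ lies in $\cW_\lambda$, and the $y$-ball of radius $\varpi\lambda/C$ lies in $\cD_\alpha$. In \eqref{sys} we have $|F|\le C\ep(r)$. The tensors $\pi$ and $dS$ are linear in $\nabla U$, with coefficients smooth in $(g,U)$, and they are bounded. Hence $|\partial F|\le C(H(\alpha)+|\partial w|)$ on $\cD_\alpha$. For $\delta\le\varpi\lambda/C$, Lemma \ref{ell}(2) gives
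\[
|\partial w|\le C_\lambda\Big(\|\partial w\|_{L^q(\cW_\lambda)}+\|\Phi\|_{L^{q/2}(\cW_\lambda)}+\ep(r)\log\frac1\delta+\delta^{3/4}H(\alpha)\Big)
\]
on $\cD_{\alpha+\varpi}$. By Proposition \ref{flat}, the first two terms contribute at most $1$ when $r$ is small. So does the last term if we take $\delta=\varpi/(C'_\lambda H(\alpha)^2)$ with $C_\lambda'$ large. The lemma follows, because $|\Gamma|+|\nabla U|\le C(|\partial w|+|dS|)$.
\end{proof}

\subsection{Uniform bounds along a sequence of scales}

\begin{proposition}\label{bounds}
If $\lambda$ is small enough, there is a sequence $r_j\to0$ along which the rescaled solutions satisfy
\[
\sup_j\ \sum_{i=1}^{K-d}\ \sup_{\cD_1}\big(|\nabla^{i-1}\Rm|+|\nabla^iU|\big)<\infty .
\]
\end{proposition}

\begin{proof}
We first bound $H$ in terms of $\cN$ at a single scale. Combining Lemma \ref{log} with \eqref{Linfty}, for $\alpha+3\varpi\le1$ we obtain
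\[
H(\alpha+3\varpi)\le C_\lambda\varpi^{-C}\big(H(\alpha)/\varpi\big)^{C_\lambda\ep(r)}\big(1+\cN(r)\big).
\]
For small $r$ the exponent $C_\lambda\ep(r)$ is at most $\frac12$. Taking $\alpha=3\varpi=2^{-k-1}$ gives
\[
H(2^{-k})\le C_\lambda2^{Ck}\big(1+\cN(r)\big)H(2^{-k-1})^{1/2},\qquad k\ge1 .
\]
The set $\cD_0$ is a compact subset of the tube, so $H\le H(0)<\infty$. Iterating in $k$, we conclude that
\[
H(1/2)\le C_\lambda\big(1+\cN(r)\big)^2 .
\]
By Lemma \ref{log}, we may now apply Lemma \ref{energy} with $\alpha=\frac23$, $\varpi=\frac16$ and
\begin{equation}\label{M}
M=C+C_\lambda\,\ep(r)\log\big(2+\cN(r)\big).
\end{equation}
From \eqref{scaling} and \eqref{L2} we get
\begin{equation}\label{recursion}
\cN(\lambda r)\le C_2\,\lambda^{2K-d}\big(2+\cN(r)\big)^{C_\lambda\ep(r)}\big(\cN(r)+\lambda^{-2K}\big),
\end{equation}
where $C_2$ does not depend on $\lambda$.

Fix $\lambda$ so small that $C_2\lambda^{2K-d}\le\frac12$. Fix $r_0$ such that \eqref{recursion} holds for all $r\le r_0$, and put
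\[
r_j=\lambda^jr_0,\qquad a_j=\max\{\cN(r_j),\lambda^{-2K}\}.
\]
Since $2+a_j\le a_j^2$, inequality \eqref{recursion} implies
\[
\log a_{j+1}\le\big(1+2C_\lambda\ep(r_j)\big)\log a_j .
\]
As $m$ is nondecreasing,
\[
\sum_j\ep(r_j)\le C_\lambda\sum_j\int_{T-r_{j+1}/2}^{T-r_{j+2}/2}m\,dt\le C_\lambda\int_0^Tm\,dt<\infty .
\]
Hence the sequence $a_j$ is bounded. The proposition follows from \eqref{M} and \eqref{Linfty}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Suppose that the fluid line through $x_0$ has no future endpoint in $\cM$. Take $K=d+k_0+3$, with $k_0$ as in (F2), and let $r_j$ be the sequence from Proposition \ref{bounds}. Let $y_j$ be the corresponding harmonic coordinates.

\emph{Step 1: smooth convergence.} The metric $G$ is a smooth function of $(g,U)$. So on $\cD_1$ the curvature of $G$ has bounded $G$-covariant derivatives up to order $K-d-2$, and $\xi,\nu,S$ have bounded $G$-covariant derivatives up to order $K-d$. In harmonic coordinates,
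\[
-\tfrac12G^{ce}\partial_c\partial_eG_{ab}+\partial G*\partial G=\ric(G)_{ab}.
\]
By interior elliptic regularity, $(g,U)$ is bounded in $C^{k_0+2}$ at any fixed distance from $\partial\cD_1$. By Proposition \ref{flat}, a subsequence converges there in $C^{k_0+1}$ to a constant state with
\[
g_\infty=-f_\infty^{-2}ds^2+\nu_\infty^{-2/n}dx^2,\qquad \xi=\partial_s .
\]
The coordinate speed of light of $g_\infty$ is $v=\nu_\infty^{1/n}/f_\infty$.

\emph{Step 2: an initial disc.} The level sets $\{\tau=1\}$ are uniformly Lipschitz graphs $s=\gamma_j(x)$, with $-C\le\gamma_j(0)\le-C^{-1}$. We may assume that they converge to a graph $s=\gamma(x)$. In the coordinates $z$, the metrics converge uniformly to $g_\infty$ on $\cW_\lambda$. So \eqref{tube} gives
\begin{equation}\label{slope}
|d\gamma|\le(1-C_0^{-2})/v\qquad\text{for }|x|<1/\lambda .
\end{equation}
Therefore the past light cone of the origin meets this graph inside $\{|x|\le R_0\}$, where $R_0$ depends only on the tube. In particular, we may assume that $b$ was chosen smaller than $1/(3R_0)$.

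Mollifying $\gamma$ slightly, we obtain a smooth graph $\Sigma$ over $\{|x|\le2R_0\}$ which still satisfies \eqref{slope}. The interior of its domain of dependence contains the segment of the $s$-axis from $\Sigma$ up to some height $s_*>0$. For large $j$, the discs $\Sigma_j=y_j^{-1}(\Sigma)$ are spacelike. They lie in $\{\frac12<\tau<2\}$ and in $\cD_1$, at a fixed distance from $\partial\cD_1$. By Step 1, the data induced on $\Sigma_j$ converge in $C^{k_0}$ to the data induced on $\Sigma$. Since $y_j-z\to0$, our fluid line meets $\Sigma_j$ at a point $z_j$ which converges to the intersection of $\Sigma$ with the $s$-axis.

\emph{Step 3: $\Sigma_j$ is acausal in $\cM$ for large $j$.} In the original metric $G$, the part of the fluid line after $z_j$ lies within distance $Cr_j$ of every point of $\Sigma_j$. If points of the $\Sigma_j$ accumulated in $\cM$, the line would have an endpoint. Hence the $\Sigma_j$ leave every compact subset of $\cM$.

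By \eqref{tube}, $t$ is monotone along causal curves in the tube, and $|dz|\le C|dt|$ along them. So for a fixed $t_1$ close to $T$ there is a compact set $Z\subset\{t=t_1\}$ with the following property: for large $j$, every past-inextendible causal curve from $\Sigma_j$ stays in the tube until it meets $Z$. In particular $\Sigma_j\subset J^+(Z)$. The set $J^+(Z)\cap J^-(Z)$ is compact by global hyperbolicity, so $\Sigma_j$ is disjoint from $J^-(Z)$ for large $j$.

It follows that a causal curve joining two points of $\Sigma_j$ stays in the tube. It then lies in $\{\frac12<\tau<2,\ |x|\le C\}$, which is contained in $\cW_\lambda$ if $\lambda$ was chosen small enough. There the metrics converge uniformly to $g_\infty$ in the coordinates $y_j$. For large $j$, this is incompatible with \eqref{slope}.

\emph{Step 4: conclusion.} By (F2), for large $j$ the integral curve of $\xi$ from $z_j$ reaches the parameter value $s=s_*/2>0$ in the maximal development of the interior of $\Sigma_j$. By Step 3 and (F1), this development embeds in $\cM$. Hence our fluid line continues in $\cM$ beyond $s=0$. This contradicts the assumption that it has no endpoint. \qed

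\subsection{Proof of Theorem \ref{main2}}
Every inextendible fluid line meets each $\Sigma_t$ exactly once, so the fluid lines identify $\cM_*$ with $\Sigma_0\times[0,T)$. Each point of $\Sigma_0$ has a coordinate ball $B$ about it such that $B\times[0,T)$ satisfies the hypotheses of Theorem \ref{main1}. By Section \ref{setup}, after shrinking $B$, this tube is the image of $\{0\le s<\beta(x),\ x\in B\}$ under the flow of $\xi$, where $\beta$ is continuous.

By Theorem \ref{main1}, the flow is also defined for $s=\beta(x)$. So for every $B'\Subset B$, the tube over $B'$ lies in the image under the flow of the compact set $\{0\le s\le\beta(x),\ x\in\overline{B'}\}$. Finitely many such sets $B'$ cover $\Sigma_0$. Hence $\cM_*$ has compact closure in $\cM$, and the remaining assertions follow from the smoothness of the solution on $\cM$. \qed

\end{document}
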